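\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\delineated}[1]{\medskip\noindent{\em #1.}}

\title{Online Stochastic Matching: Optimal at Every Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online bipartite matching with i.i.d.\ arrivals when the algorithm is not told how many arrivals there will be. With a known distribution and a known horizon, D\"utting, Feldman and Molina recently showed that the optimal ratio is $\Gamma=1-e^{1-e}\simeq 0.8206$. Their policy is built from the offline optimum for the given horizon, and it does not run in polynomial time. Without the horizon, the best previous guarantee we know of is the $0.696$ of Ranking.

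Our main result is that the horizon is not needed. A greedy rule, which sends each impression to the free advertiser that has been offered the least expected traffic, achieves $\Gamma-\epsilon$. With high probability it does so on all prefixes of the input at once, apart from those whose optimum is below a constant. It solves no offline problem and runs in near-linear total time.

We also consider an unknown distribution. On instances where the offline optimum serves almost all advertisers, we show that Ranking achieves $1-e^{-\gamma}/2\simeq 0.719$, where $\gamma$ is Euler's constant. Both proofs use the Poisson--exponential duality of D\"utting et al.\ as a lower bound on the traffic that reaches the free advertisers. The second rests on a measure-preserving change of the random ranks.
\end{abstract}

\section{Introduction}

We use the vocabulary of display advertising, in which Feldman, Mehta, Mirrokni and Muthukrishnan~\cite{FMMM} posed the problem.

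\medskip
\noindent{\em (Online Stochastic Matching)} A bipartite graph $G=(A,I,E)$ joins advertisers $A$ to impression types $I$. Impressions are drawn independently from a distribution $p$ on $I$. Each must at once be given to a free adjacent advertiser or be dropped. The goal is to match many advertisers, compared with a maximum matching of the impressions that arrived. \hfill\qed

\medskip
For adversarial arrivals the optimal ratio is $1-1/e$~\cite{KVV}. Feldman et al.\ showed that i.i.d.\ arrivals with integral expected counts allow $0.67$. A long line of work raised this to $0.7299$~\cite{BSSX} for integral counts and to $0.716$~\cite{HSY} in general. D\"utting, Feldman and Molina~\cite{DFM} then proved that the optimal ratio is
\[
\Gamma=1-e^{1-e}\simeq 0.8206,
\]
matching an upper bound of Chierichetti, Giacchini, Panconesi and Vattani~\cite{CGPV}.

These stochastic algorithms all follow the plan of~\cite{FMMM}: solve an offline problem, then let its solution guide the online choices. The offline problem depends on the distribution $p$ and on the {\em horizon}, that is, the number of arrivals. Ranking uses neither, and its known guarantee is $0.696$~\cite{MY}. Not knowing $p$ strictly lowers the optimal ratio~\cite{DFM}. We ask what it costs not to know the horizon, and how much can be kept when $p$ is unknown as well.

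\subsection{Our Results and Techniques.}

\begin{itemize}
\item An unknown horizon costs nothing (Theorem~\ref{thm:main}). One algorithm achieves $\Gamma-\epsilon$ at every horizon. The guarantee holds with high probability, which is the notion used in~\cite{FMMM}. It holds for all prefixes simultaneously, so an adversary may watch the run and choose when to stop. The expected total time is $\tilde O(|G|/\epsilon)$, plus constant time per impression.

\item If $p$ is also unknown, Ranking matches in expectation at least $0.719\,m-0.86\,(m-\E[\OPT])$ of the $m$ advertisers under Poisson arrivals (Theorem~\ref{thm:ranking}). This improves on $0.696$ whenever $\E[\OPT]\ge 0.86\,m$.
\end{itemize}

The second result is partial. We do not improve the worst-case ratio for an unknown distribution over all instances, and we do not improve it for random order.

Our starting point is the duality theorem of~\cite{DFM}. It says that Hall's deficiency has the same mean in two settings: random arrivals with unit demands, and expected arrivals with independent exponential demands. D\"utting et al.\ solve the second offline problem and follow the posterior mean of its solution. We use the theorem only in the analysis. If the free advertisers look like those with large exponential demands, then a lot of traffic must be adjacent to them. A greedy algorithm collects all of that traffic without knowing why it is there.

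For the main result, the demand of a free advertiser is its {\em load} plus a fresh exponential variable. The load is the expected traffic it has been offered so far. We measure progress by the one-advertiser potential of~\cite{DFM}. This potential depends on the horizon, but at every horizon it orders the advertisers in the same way, namely by load. So one rule serves all horizons.

For Ranking, we build the demands from the ranks. We show that a piecewise linear map of the ranks preserves the uniform measure and gives the largest demands to the free advertisers of low rank. The resulting inequalities can be integrated in closed form.

\subsection{Other Related Work.}

Further steps between~\cite{FMMM} and~\cite{DFM} include \cite{BK,MOS,JL,HS}. Teng and Yang~\cite{TY} study the computational hardness of the problem, and report $0.716$ as the best known polynomial-time ratio.

Our algorithm is an adaptation of Stochastic Balance, which Mehta and Panigrahi~\cite{MP} introduced for adversarial arrivals with stochastic rewards. That algorithm descends from Balance~\cite{KP}. The duality (Fact~\ref{fact:dual}), the exponential view of a free advertiser's demand, and the function $D$ of Section~\ref{sec:perf} are due to~\cite{DFM}. What we add for Theorem~\ref{thm:main} is the analysis of the horizon-free rule and the uniform concentration.

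Karande, Mehta and Tripathi~\cite{KMT} and Mahdian and Yan~\cite{MY} analyze Ranking under an unknown distribution by reducing to random order. Peng and Tang~\cite{PT} show that this style of analysis cannot pass $0.703$, even though it may assume a perfect matching. Theorem~\ref{thm:ranking} passes that value on near-perfect instances by using the independence of the arrivals.

\subsection{Applied Motivation: Uncertain Traffic Volume.}

An ad server may know the mix of its traffic much better than the volume. The mix reflects the audience of a site, while the volume moves with the news and the season. A plan computed for the wrong volume protects the wrong contracts. Our algorithm takes only the mix as input, and at serving time it follows one pointer per impression type. It also tolerates small errors and drift in the mix (Section~\ref{sec:concl}).

\section{Preliminaries}

Let $m=|A|$ and $|G|=|A|+|I|+|E|$. An advertiser of capacity $c$ can be replaced by $c$ copies, so we take all capacities to be $1$. Write $\ALG_n$ and $\OPT_n$ for the sizes of the online and the maximum matching on the first $n$ impressions, and put $\nu_n=\E[\OPT_n]$.

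Separate consecutive impressions by independent exponential gaps of mean $1$. Then type $i$ arrives as a Poisson process of rate $p_i$. In the {\em Poisson model} these times are part of the input. In the i.i.d.\ model the algorithm draws them itself. Write $\ALG(T)$ and $\OPT(T)$ for the values at time $T$, and put $\mu(T)=\E[\OPT(T)]$. Keeping a random part of a maximum matching shows that
\begin{equation}\label{eq:thin}
\nu_k\ge \tfrac kn\,\nu_n\quad(k\le n),\qquad\qquad \mu(T')\ge\tfrac{T'}{T}\,\mu(T)\quad(T'\le T).
\end{equation}

When we analyze a fixed horizon $T$, we rescale time so that the horizon is $1$. Type $i$ then has rate $\lambda_i=Tp_i$, and we write $\mu=\mu(T)$. This rescaling does not change the behavior of either algorithm. For $B\subseteq A$, let $\lambda(B)$ be the total rate of the types with a neighbor in $B$. For a vector $z$, let $z(B)=\sum_{a\in B}z_a$.

\subsection{Deficiency and Concentration.}

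For a vector $z\ge0$ of demands, define the {\em deficiency}
\[
\Delta(z)=\max_{B\subseteq A}\ \bigl(z(B)-\lambda(B)\bigr).
\]
It is nonnegative, and it is nondecreasing and $1$-Lipschitz in each coordinate. We use three facts. The first two are proved in the appendix.

\begin{fact}[D\"utting, Feldman and Molina~\cite{DFM}]\label{fact:dual}
If $Z=(Z_a)_{a\in A}$ has independent exponential coordinates of mean $1$, then $\E[\Delta(Z)]=m-\mu$.
\end{fact}

For the next fact, consider an online algorithm in the Poisson model. Let $N_a(t)$ indicate that $a$ is matched by time $t$, and let $s_a(t)$ be the intensity of $N_a$. Put $X_t=\sum_a\int_0^ts_a$. Call a process $L$ {\em tame} if
\[
L_t=\sum_a\int_0^tJ_a\,(s_a\,dt-dN_a)
\]
for some predictable processes $J_a$ with values in $[0,1]$.

\begin{fact}\label{fact:mart}
A tame process is a martingale of mean zero. For all $\theta,r>0$, with probability at least $1-e^{-r}$ it satisfies $L_t\le\theta X_t/2+r/\theta$ for all $t$.
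\end{fact}

The last fact is the tail bound of Boucheron, Lugosi and Massart for configuration functions. It applies because $\OPT_n$ is the largest size of a matchable subsequence of independent draws, and every subsequence of a matchable sequence is matchable.

\begin{fact}[\cite{BLM}]\label{fact:opt}
For $u>0$, $\Pr[\OPT_n\ge\nu_n+u]\le\exp\bigl(-u^2/(2\nu_n+2u/3)\bigr)$. In particular, if $\nu_n\le v$ and $0<\eta\le1$, then $\Pr[\OPT_n\ge(1+\eta)v]\le e^{-\eta^2v/3}$.
\end{fact}

\section{Hardness}

No algorithm can pass $\Gamma$, even when it is told the horizon.

\begin{theorem}[\cite{CGPV}; see~\cite{DFM} for the Poisson model]\label{thm:hard}
For every $\epsilon>0$ there are instances, with arbitrarily large expected optimum, on which every online algorithm has $\E[\ALG]\le(\Gamma+\epsilon)\E[\OPT]$. This holds in both models, with the distribution and the horizon known.
\end{theorem}

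One should not take for granted that the horizon can be dropped. With edge weights and irrevocable matches, a constant ratio is possible for a known horizon~\cite{TY}. The following standard type of example shows that none is possible for an unknown one.

Take one advertiser and types $k=1,\dots,W$, where $W\ge2$. Type $k$ has weight $W^k$ and Poisson rate $W^{-2k}$. Run any algorithm forever. For some $k$, it matches type $k$ with probability at most $1/W$. Consider the horizon $W^{2k}$. Lighter types contribute at most $W^{k-1}$, and heavier types contribute at most $2W^{k-1}$ in expectation. So the algorithm earns at most $4W^{k-1}$, while the optimum earns at least $(1-1/e)W^k$. The ratio is below $7/W$.

\section{Algorithms That Ignore the Horizon}

\subsection{The Balance Algorithm: Reaching $1-e^{1-e}$.}

\begin{theorem}\label{thm:main}
Let $0<\eta\le1/20$. The Balance algorithm with parameter $\eta$ is given $G$ and $p$, but no horizon. On every instance it satisfies the following.
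\begin{enumerate}
\item[(a)] For every $T>0$, $\ \E[\ALG(T)]\ge\frac{\Gamma}{1+\eta}\,\E[\OPT(T)]$.
\item[(b)] For every $K>0$, with probability at least $1-\frac{20}{\eta}e^{-\eta^2K/3}$,
\[
\ALG_n\ge(\Gamma-14\eta)\,\OPT_n\qquad\text{for all $n$ with $\OPT_n>2K$.}
\]
\item[(c)] It uses $O(\eta^{-1}|G|\log|G|)$ arithmetic operations in expectation over the whole run, plus $O(1)$ operations and one exponential random number per impression.
\end{enumerate}
The constant $\Gamma$ is the best possible.
\end{theorem}

\subsubsection{The Algorithm.}

Every advertiser $a$ has a {\em load} $x_a(t)$, which starts at $0$. Its {\em class} is $\lfloor x_a/\eta\rfloor$. Let $U_t$ be the set of free advertisers at time $t$.
\begin{itemize}
\item Each type with a free neighbor {\em points} to its free neighbor of smallest class. Ties are broken by a fixed order on $A$.
\item Let $s_a(t)$ be the total rate of the types that point to $a$. Loads grow continuously according to $x_a'=s_a$.
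\item An arriving impression is matched to the advertiser that its type points to, if there is one.
\end{itemize}
Pointers change only when an advertiser is matched or changes class. This happens finitely often in bounded time, so the process is well defined. The rate $s_a$ is the intensity of $N_a$, and it is zero once $a$ is matched. In the notation of Fact~\ref{fact:mart}, $X_t=\sum_ax_a(t)$.

\subsubsection{Performance of the Algorithm.}\label{sec:perf}

Fix a horizon and rescale it to $1$. Put $c(t)=e^{1-t}-1$, and define
\[
D(t,x)=e^{-(1+x)c(t)},\qquad g(t,x)=(1+c(t))\,D(t,x),\qquad \Phi_t=\sum_{a\in U_t}D(t,x_a(t)).
\]
Here $D(t,x)$ is the probability that an advertiser with load $x$ at time $t$ would stay free until time $1$ if its load obeyed $x'=1+x$. We have
\[
\Phi_0=(1-\Gamma)m,\qquad \Phi_1=m-\ALG(1).
\]
The function $g$ is positive and nonincreasing in $x$. It is $1$-Lipschitz in $x\ge0$, because $|\partial_xg|\le(c+c^2)e^{-c}\le e^{-1}+4e^{-2}<1$. Since $c'=-(1+c)$,
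\begin{equation}\label{eq:gint}
\int_0^1g(t,0)\,dt=\int_0^{e-1}e^{-c}\,dc=\Gamma.
\end{equation}

\begin{lemma}\label{lem:drift}
There is a tame process $M$ such that
\[
\Phi_1-\Phi_0=\int_0^1\sum_{a\in U_t}g(t,x_a)\,(1+x_a-s_a)\,dt+M_1.
\]
\end{lemma}

\begin{proof}
We have $\partial_tD=(1+x)g$ and $\partial_xD=-cD$. When $a$ is matched, $\Phi$ drops by $D(t,x_a)$. Hence
\begin{align*}
d\Phi_t&=\sum_{a\in U_t}\bigl((1+x_a)g-cDs_a\bigr)\,dt-\sum_aD\,dN_a\\
&=\sum_{a\in U_t}g\,(1+x_a-s_a)\,dt+\sum_aD\,(s_a\,dt-dN_a),
\end{align*}
where $g$ and $D$ are evaluated at $(t,x_a)$. Finally, $D\in[0,1]$.
\end{proof}

The algorithm therefore keeps pace with the potential as long as, on average, $s_a\ge1+x_a$. We now bound the shortfall in terms of the optimum.

\subsubsection{Bound on the optimal solution.}

For a set $U\subseteq A$ and a load vector $x$, give each advertiser its load as a demand. Add an independent exponential variable to the demand of each advertiser in $U$. Let
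\[
h(U,x)=\E\bigl[\Delta(x+Z\one_U)\bigr],\qquad\Delta_t=h(U_t,x(t)),
\]
where the expectation is over $Z$ only, and $Z\one_U$ is $Z$ with the coordinates outside $U$ set to zero.

\begin{lemma}\label{lem:delta}
We have $\Delta_0=m-\mu$, and the process $\Delta_t-\Delta_0$ is tame.
\end{lemma}

\begin{proof}
The first claim is Fact~\ref{fact:dual}. If $f$ is Lipschitz and $Z$ is exponential with mean $1$, integration by parts gives $\frac{d}{dx}\E f(x+Z)=\E f(x+Z)-f(x)$. So for $a\in U$,
\[
\frac{\partial h}{\partial x_a}(U,x)=h(U,x)-h(U\setminus\{a\},x)=:J_a.
\]
Since $\Delta$ is nondecreasing and $1$-Lipschitz in coordinate $a$, we have $0\le J_a\le\E[Z_a]=1$. Between matches, $\Delta_t$ grows at rate $\sum_aJ_as_a$. When $a$ is matched, it drops by $J_a$.
\end{proof}

The next lemma is the only place where the choice of pointers enters the ratio.

\begin{lemma}\label{lem:key}
At every time $t$,
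\[
\sum_{a\in U_t}g(t,x_a)\,(1+x_a-s_a)\ \le\ g(t,0)\,\Delta_t+\eta\sum_as_a.
\]
\end{lemma}

\begin{proof}
Let $B_k$ be the set of free advertisers of class at most $k$. A type with a neighbor in $B_k$ points into $B_k$, so $s(B_k)=\lambda(B_k)$. Taking $B=B_k$ in the definition of $\Delta$ gives
\begin{equation}\label{eq:level}
\sum_{a\in B_k}(1+x_a-s_a)=\E\bigl[x(B_k)+Z(B_k)-\lambda(B_k)\bigr]\le\Delta_t.
\end{equation}
Let $k^*$ be at least the largest class, and put $g_k=g(t,k\eta)$. Multiply \eqref{eq:level} by $g_k-g_{k+1}$ for $k<k^*$, and by $g_{k^*}$ for $k=k^*$. These weights are nonnegative and sum to $g_0$. Adding the inequalities gives
\[
\sum_{a\in U_t}\bar g_a\,(1+x_a-s_a)\le g(t,0)\,\Delta_t,\qquad\text{where }\bar g_a=g_{\lfloor x_a/\eta\rfloor}.
\]
By monotonicity and the Lipschitz bound, $\bar g_a-\eta\le g(t,x_a)\le\bar g_a$. Use the upper bound on the terms $1+x_a$ and the lower bound on the terms $s_a$.
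\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main}.}

Lemmas~\ref{lem:drift}, \ref{lem:delta} and~\ref{lem:key}, together with \eqref{eq:gint}, give
\[
m-\ALG(1)\le(1-\Gamma)m+\Gamma(m-\mu)+\int_0^1g(t,0)(\Delta_t-\Delta_0)\,dt+\eta X_1+M_1.
\]
The terms in $m$ cancel. So on every run,
\begin{equation}\label{eq:path}
\ALG(1)+\eta X_1\ \ge\ \Gamma\mu-M_1-\int_0^1g(t,0)(\Delta_t-\Delta_0)\,dt.
\end{equation}

\delineated{Expectation} The process $X_t-\ALG(t)$ is tame, with $J_a=1$. Hence $\E[X_1]=\E[\ALG(1)]$. Taking expectations in \eqref{eq:path} proves (a).

\delineated{One horizon} Apply Fact~\ref{fact:mart} with $\theta=\eta$ and $r=\eta^2\mu$ to the three tame processes $M_t$, $\Delta_t-\Delta_0$ and $X_t-\ALG(t)$. With probability at least $1-3e^{-\eta^2\mu}$, each is at most $\eta X_1/2+\eta\mu$ throughout $[0,1]$. The third bound gives $X_1\le2\ALG(1)+2\eta\mu$. Then \eqref{eq:path} gives
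\[
\ALG(1)\ge\Gamma\mu-2\eta X_1-2\eta\mu\ge(\Gamma-6\eta)\mu-4\eta\,\ALG(1).
\]
Returning to the original time scale, we have shown that for every $T$,
\begin{equation}\label{eq:oneT}
\Pr\bigl[\ALG(T)<(\Gamma-10\eta)\mu(T)\bigr]\le3e^{-\eta^2\mu(T)}.
\end{equation}

\delineated{One prefix} Let $v\ge\eta^{-2}$, and let $n$ satisfy $\nu_n\ge v$. Then $n\ge v$. Put $T=(1-\eta)n$, and let $Q$ be the number of arrivals by time $T$, a Poisson variable of mean $T$. By \eqref{eq:thin},
\[
\mu(T)\ge\frac{\nu_n}{n}\,\E[\min(Q,n)]\ge\frac{\nu_n}{n}\Bigl(T-\tfrac12\sqrt T\Bigr)\ge(1-2\eta)v.
\]
The Poisson tail bound gives $\Pr[Q>n]\le e^{-\eta^2n/2}$. If $Q\le n$, then $\ALG_n\ge\ALG(T)$. With \eqref{eq:oneT} this yields
\begin{equation}\label{eq:onen}
\Pr\bigl[\ALG_n<(\Gamma-12\eta)v\bigr]\le4e^{-\eta^2v/2}.
\end{equation}

\delineated{All prefixes} We may assume $K\ge\eta^{-2}$, since otherwise (b) is vacuous. For $k\ge0$ let $v_k=K(1+\eta)^k$, and consider two events:
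\begin{itemize}
\item $\ALG_n\ge(\Gamma-12\eta)v_k$ for all $n$ with $\nu_n\ge v_k$;
\item $\OPT_n\le(1+\eta)v_k$ for all $n$ with $\nu_n<v_k$.
\end{itemize}
Both $\ALG_n$ and $\OPT_n$ are nondecreasing in $n$. So the first event fails with probability at most $4e^{-\eta^2v_k/2}$, by \eqref{eq:onen} for the least such $n$. The second fails with probability at most $e^{-\eta^2v_k/3}$, by Fact~\ref{fact:opt}, because the failure events for successive $n$ are nested. Since $v_k\ge K(1+k\eta)$ and $\eta^2K\ge1$, the total failure probability is at most
\[
\sum_{k\ge0}5e^{-\eta^2v_k/3}\le\frac{5e^{-\eta^2K/3}}{1-e^{-\eta/3}}\le\frac{20}{\eta}\,e^{-\eta^2K/3}.
\]
Suppose that all the events hold and that $\OPT_n>2K$. The second event for $k=0$ shows that $\nu_n\ge v_0$. Choose $k$ with $v_k\le\nu_n<v_{k+1}$. Then
\[
\frac{\ALG_n}{\OPT_n}\ge\frac{(\Gamma-12\eta)v_k}{(1+\eta)^2v_k}\ge\Gamma-14\eta,
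\]
which proves (b).

\delineated{Running time} Each type keeps its free neighbors in a heap ordered by class and then by the fixed order. Each advertiser stores its rate, its load at the last change of rate, and the time at which it is due to change class. These due times are kept in one global heap. On an arrival, we advance the clock, process the class changes that have come due, and follow the pointer.

When $a$ changes class or is matched, we update $\deg(a)$ heaps. Each update moves at most one pointer, and so changes at most two rates and two due times. The cost is $O(\deg(a)\log|G|)$. Advertiser $a$ changes class at most $x_a(\infty)/\eta$ times, and $\E[x_a(\infty)]=\Pr[a\text{ is ever matched}]\le1$. Summing over $a$ proves (c).

\delineated{Tightness} Theorem~\ref{thm:hard} shows that $\Gamma$ cannot be raised in (a). It cannot be raised in (b) either, since on instances with a large expected optimum (b) implies the corresponding bound in expectation. \hfill\qed

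\subsection{The Ranking Algorithm: An Unknown Distribution.}

Ranking~\cite{KVV} gives each advertiser $a$ an independent uniform rank $y_a\in(0,1)$. It matches each impression to its free neighbor of smallest rank. It uses neither $p$ nor the horizon.

\begin{theorem}\label{thm:ranking}
On every instance and for every $T>0$, Ranking satisfies
\[
\E[\ALG(T)]\ \ge\ \Bigl(1-\frac{e^{-\gamma}}2\Bigr)m-0.86\,\bigl(m-\mu(T)\bigr),
\]
where $\gamma$ is Euler's constant and $1-e^{-\gamma}/2>0.7192$.
\end{theorem}

For exactly $n$ arrivals the same bound holds up to an additive $2\sqrt n$. Indeed, a Poisson count of mean $n$ differs from $n$ by at most $\sqrt n$ in expectation, and each further impression changes $\ALG$ and $\OPT$ by at most $1$.

\subsubsection{Turning ranks into demands.}

Rescale the horizon to $1$. Fix a time $t$ and the impressions that have arrived by then, and assume that the ranks are distinct. Ranking's matching can also be built by letting the advertisers act in order of rank, each taking its earliest untaken neighbor~\cite{KVV}. To see this, note that the advertiser of smallest rank gets its earliest neighbor in both procedures, remove that pair, and use induction.

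Define the {\em level} $\ell_a$ from the run without $a$, as follows.
\begin{itemize}
\item If no impression adjacent to $a$ has arrived, then $\ell_a=0$.
\item If some such impression stays unmatched, then $\ell_a=1$.
\item Otherwise, $\ell_a$ is the largest rank of an advertiser that takes such an impression.
\end{itemize}
The level does not depend on $y_a$. Advertisers of rank below $y_a$ act in the same way with and without $a$. Hence $a$ is free at time $t$ exactly when $y_a>\ell_a$. Put
\[
q_a=\begin{cases}y_a-\ell_a&\text{if $a$ is free at time $t$,}\\[2pt] 1-y_a&\text{if $a$ is matched by time $t$.}\end{cases}
\]

\begin{lemma}\label{lem:uniform}
For every fixed sequence of impressions, the $q_a$ are independent and uniform on $(0,1)$.
\end{lemma}

\begin{proof}
Split the cube of rank vectors into simplices according to the order of the ranks. On each simplex the matching is fixed. The level of a free advertiser is then either $0$ or the rank of one fixed earlier advertiser. So the map $y\mapsto q$ is affine on the simplex, and its matrix is triangular with diagonal entries $\pm1$. It therefore preserves volume on each simplex. It maps into the unit cube, so it suffices to show that it is injective.

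Let $y\ne y'$, and let $w$ be the smallest value of $\min(y_a,y'_a)$ over the advertisers with $y_a\ne y'_a$. By symmetry we may assume that $y_a=w<y'_a$ for some $a$. The advertisers of rank below $w$ are the same under $y$ and $y'$. They have the same ranks and take the same impressions. There are two cases.
\begin{itemize}
\item Suppose $a$ is free under $y$. Then those advertisers take all impressions adjacent to $a$. So $\ell'_a=\ell_a$, and $q'_a=y'_a-\ell_a>q_a$.
\item Suppose $a$ is matched under $y$, so that $q_a=1-w$. Then some impression adjacent to $a$ is not taken by those advertisers, and $\ell'_a\ge w$. Now $q'_a$ is either $1-y'_a$ or $y'_a-\ell'_a$, and both are less than $1-w$.
\end{itemize}
In both cases $q\ne q'$.
\end{proof}

\subsubsection{Bound on the optimal solution.}

Let $B_y(t)$ be the set of advertisers that are free at time $t$ and have rank at most $y$. Put $u(y,t)=\sum_a\Pr[\ell_a<y]$, where the levels are those at time $t$. Since $\ell_a$ is independent of $y_a$, we have $\E|B_y(t)|=\int_0^yu(y',t)\,dy'$.

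\begin{lemma}\label{lem:flow}
For all $y$ and $t$,
\[
-\frac{\partial}{\partial t}\E|B_y(t)|\ \ge\ \int_0^y\ln\frac1{y-y'}\ u(y',t)\,dy'-(m-\mu).
\]
\end{lemma}

\begin{proof}
An impression is matched into $B_y(t)$ exactly when it has a neighbor there. So the left side equals $\E[\lambda(B_y(t))]$. By Lemma~\ref{lem:uniform}, the variables $Z_a=\ln(1/q_a)$ are independent exponentials of mean $1$. On every run, $Z(B_y(t))-\lambda(B_y(t))\le\Delta(Z)$. Fact~\ref{fact:dual} thus gives
\[
\E[\lambda(B_y(t))]\ge\E[Z(B_y(t))]-(m-\mu).
\]
Condition on the impressions and on all ranks except $y_a$. If $\ell_a\ge y$, then $a$ contributes nothing to $Z(B_y(t))$. If $\ell_a<y$, its expected contribution is
\[
\int_{\ell_a}^y\ln\frac1{y'-\ell_a}\,dy'=\int_0^y\ln\frac1{y-y'}\ \one[\ell_a<y']\,dy'.
\]
Take expectations and sum over $a$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:ranking}.}

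For $\alpha\ge0$ define the harmonic number
\[
H_\alpha=\int_0^1\frac{1-(1-v)^\alpha}{v}\,dv=\sum_{k\ge1}\Bigl(\frac1k-\frac1{k+\alpha}\Bigr).
\]
It is concave in $\alpha$, with $H_0=0$ and $H_1=1$, so $H_\alpha\ge\alpha$ on $[0,1]$. Termwise integration gives $\int_0^1H_\alpha\,d\alpha=\gamma$. For $\alpha>0$ and $y'<1$, substitute $y=y'+(1-y')v$ and integrate by parts to get
\begin{equation}\label{eq:beta}
\int_{y'}^1\alpha(1-y)^{\alpha-1}\ln\frac1{y-y'}\,dy=(1-y')^\alpha\bigl(H_\alpha-\ln(1-y')\bigr).
\end{equation}

Consider the moments
\[
F(\alpha,t)=\int_0^1(1-y)^\alpha\,u(y,t)\,dy.
\]
For $\alpha>0$ we also have $F(\alpha,t)=\int_0^1\alpha(1-y)^{\alpha-1}\,\E|B_y(t)|\,dy$. Integrate Lemma~\ref{lem:flow} against the probability density $\alpha(1-y)^{\alpha-1}$, and use \eqref{eq:beta}:
\begin{align*}
\partial_tF&\le-\int_0^1(1-y)^\alpha\bigl(H_\alpha-\ln(1-y)\bigr)u(y,t)\,dy+(m-\mu)\\
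&=-H_\alpha F+\partial_\alpha F+(m-\mu).
\end{align*}
So $\Psi(t)=F(1-t,t)$ satisfies $\Psi'\le-H_{1-t}\Psi+(m-\mu)$ on $(0,1)$. It is continuous on $[0,1]$, with $\Psi(0)=m/2$ and $\Psi(1)=m-\E[\ALG(1)]$. Integrating the inequality gives
\[
m-\E[\ALG(1)]\le\frac{e^{-\gamma}}{2}\,m+(m-\mu)\int_0^1\exp\Bigl(-\int_0^\alpha H_\beta\,d\beta\Bigr)d\alpha.
\]
The last integral is at most $\int_0^1e^{-\alpha^2/2}\,d\alpha\le1-\frac16+\frac1{40}<0.86$. \hfill\qed

\section{Concluding Remarks}\label{sec:concl}

\noindent{\bf Errors and drift in the forecast.}
Suppose that type $i$ really arrives at a deterministic, time-varying rate between $(1-\delta)p_i$ and $(1+\delta)p_i$, while Balance computes loads from $p$. Then the true intensity of $N_a$ is within $\delta s_a$ of $s_a$. Lemma~\ref{lem:key} and inequality \eqref{eq:path} are statements about individual runs, and they are unchanged. The processes $M_t$ and $\Delta_t-\Delta_0$ now have mean at most $\delta\,\E[X_1]$, and $\E[X_1]\le\E[\ALG]/(1-\delta)$. By \eqref{eq:thin}, the true expected optimum is at most $(1+\delta)\mu$. So the ratio in expectation is $\Gamma-O(\eta+\delta)$ at every horizon.

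\medskip
\noindent{\bf Unknown distributions.}
The proof of Theorem~\ref{thm:ranking} charges $0.86$ for each advertiser that the optimum leaves free. A ratio of $0.719$ on all instances would follow if this charge could be lowered to $0.719$. We do not know how to do that. The proof also uses only the randomness of the ranks to build the demands, and the arrival times could supply more.

\medskip
\noindent{\bf Random order.}
Fact~\ref{fact:dual} has no direct counterpart for a fixed graph in random order. A bare perfect matching has no deficiency, yet it cannot meet exponential demands. Whether any algorithm does better than Ranking in that model remains open.

\medskip
\noindent{\bf Vertex weights.}
With weights, the order that the potential induces on the advertisers does depend on the horizon. It would be interesting to find the optimal horizon-free ratio in that case.

\begin{thebibliography}{99}
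\small
\bibitem{BK} B.~Bahmani and M.~Kapralov. Improved bounds for online stochastic matching. ESA 2010.
\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. A sharp concentration inequality with applications. {\em Random Structures and Algorithms} 16, 2000.
\bibitem{BSSX} B.~Brubach, K.~A. Sankararaman, A.~Srinivasan and P.~Xu. Online stochastic matching: new algorithms and bounds. {\em Algorithmica} 82, 2020.
\bibitem{CGPV} F.~Chierichetti, M.~Giacchini, A.~Panconesi and A.~Vattani. A new impossibility result for online bipartite matching problems. arXiv:2504.14251, 2025.
\bibitem{DFM} P.~D\"utting, M.~Feldman and M.~Molina. Optimal online stochastic matching. arXiv:2610.19866, 2026.
\bibitem{FMMM} J.~Feldman, A.~Mehta, V.~Mirrokni and S.~Muthukrishnan. Online stochastic matching: beating $1-1/e$. FOCS 2009.
\bibitem{HS} Z.~Huang and X.~Shu. Online stochastic matching, Poisson arrivals, and the natural linear program. STOC 2021.
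\bibitem{HSY} Z.~Huang, X.~Shu and S.~Yan. The power of multiple choices in online stochastic matching. STOC 2022.
\bibitem{JL} P.~Jaillet and X.~Lu. Online stochastic matching: new algorithms with better bounds. {\em Mathematics of Operations Research} 39, 2014.
\bibitem{KP} B.~Kalyanasundaram and K.~Pruhs. An optimal deterministic algorithm for online $b$-matching. {\em Theoretical Computer Science} 233, 2000.
\bibitem{KMT} C.~Karande, A.~Mehta and P.~Tripathi. Online bipartite matching with unknown distributions. STOC 2011.
\bibitem{KVV} R.~Karp, U.~Vazirani and V.~Vazirani. An optimal algorithm for on-line bipartite matching. STOC 1990.
\bibitem{MY} M.~Mahdian and Q.~Yan. Online bipartite matching with random arrivals: an approach based on strongly factor-revealing LPs. STOC 2011.
\bibitem{MOS} V.~Manshadi, S.~Oveis Gharan and A.~Saberi. Online stochastic matching: online actions based on offline statistics. {\em Mathematics of Operations Research} 37, 2012.
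\bibitem{MP} A.~Mehta and D.~Panigrahi. Online matching with stochastic rewards. FOCS 2012.
\bibitem{PT} B.~Peng and Z.~G. Tang. Revisiting Ranking for online bipartite matching with random arrivals: the primal-dual analysis. EC 2025.
\bibitem{TY} Y.~Teng and Z.~Yang. Computational hardness of online stochastic matching. arXiv:2611.23157, 2026.
\end{thebibliography}

\appendix

\section{Deficiency and Concentration}

Fact~\ref{fact:dual} is the offline duality theorem of~\cite{DFM}, written in terms of deficiency. For completeness we include a proof. It follows their method of reducing to chains by an Euler characteristic.

\begin{proof}[Proof of Fact~\ref{fact:dual}]
\emph{Step 1: reduction to chains.}
Let $d$ be a supermodular function on the subsets of $A$, and let $\mathcal F=\{B:d(B)>0\}$. We claim that
\begin{equation}\label{eq:euler}
\one[\mathcal F\ne\emptyset]=\sum_{k\ge1}\ \sum_{B_1\subsetneq\dots\subsetneq B_k}(-1)^{k-1}\,\one[B_1,\dots,B_k\in\mathcal F].
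\end{equation}
This is clear if $\mathcal F$ is empty, so assume it is not. For $B\in\mathcal F$, let $f(B)$ be the sum of the terms with $B_k=B$. Removing the top set of a chain shows that $f(B)=1-\sum_{B'\in\mathcal F,\,B'\subsetneq B}f(B')$. That is,
\begin{equation}\label{eq:mobius}
\sum_{B\in\mathcal F,\ B\subseteq C}f(B)=1\qquad\text{for every }C\in\mathcal F.
\end{equation}
Let $B^*$ maximize $d$. For $B\in\mathcal F$, supermodularity gives
\[
d(B\cup B^*)\ge d(B)+d(B^*)-d(B\cap B^*)\ge d(B),
\]
so $B\cup B^*\in\mathcal F$. For $C\in\mathcal F$ with $C\supseteq B^*$, let $\hat f(C)$ be the sum of $f(B)$ over the $B\in\mathcal F$ with $B\cup B^*=C$. By \eqref{eq:mobius}, the values $\hat f(C')$ over $C'\in\mathcal F$ with $B^*\subseteq C'\subseteq C$ sum to $1$. By induction on $|C|$, $\hat f(B^*)=1$ and $\hat f(C)=0$ for all other $C$. Hence $\sum_{B\in\mathcal F}f(B)=1$, which is \eqref{eq:euler}.

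\emph{Step 2: chains.}
Let $N(B)$ be the number of impressions in $[0,1]$ with a neighbor in $B$. The functions $|B|-N(B)$ and $Z(B)-\lambda(B)$ are both supermodular. Fix a chain $B_1\subsetneq\dots\subsetneq B_k$, and order the advertisers so that each $B_l$ is a prefix. Form a Poisson process of rate $1$ whose successive gaps are the $Z_a$ in this order, followed by further independent gaps. Its counts at the times $\lambda(B_1),\dots,\lambda(B_k)$ have the same joint law as $N(B_1),\dots,N(B_k)$. Moreover, $Z(B_l)>\lambda(B_l)$ exactly when the count at time $\lambda(B_l)$ is less than $|B_l|$. So each term of \eqref{eq:euler} has the same expectation for the two functions, and
\begin{equation}\label{eq:hall}
\Pr\bigl[\exists B:\ |B|>N(B)\bigr]=\Pr\bigl[\exists B:\ Z(B)>\lambda(B)\bigr].
\end{equation}

\emph{Step 3: means.}
By the deficiency form of Hall's theorem, $R:=\max_B(|B|-N(B))=m-\OPT(1)$. Apply \eqref{eq:hall} after adding a type of rate $\rho$ that is adjacent to all advertisers. This gives $\Pr[R>Q_\rho]=\Pr[\Delta(Z)>\rho]$, where $Q_\rho$ is Poisson with mean $\rho$ and independent of $R$. For each integer $j\ge0$ we have $\int_0^\infty\Pr[Q_\rho<j]\,d\rho=j$. Integrating over $\rho$ yields $\E[\Delta(Z)]=\E[R]=m-\mu$.
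\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:mart}]
The integrands are bounded and predictable, and the total intensity is bounded, so $L$ is a martingale of mean zero. No two of the $N_a$ jump together. By the exponential formula for counting processes,
\[
\exp\Bigl(\theta L_t-\sum_a\int_0^t\bigl(e^{-\theta J_a}-1+\theta J_a\bigr)s_a\,dt\Bigr)
\]
is a nonnegative local martingale that starts at $1$. For $v\ge0$ we have $e^{-v}-1+v\le v^2/2$. So this process is at least $\exp(\theta L_t-\theta^2X_t/2)$. By Ville's inequality, it ever exceeds $e^r$ with probability at most $e^{-r}$.
\end{proof}

\end{document}
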